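\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\DeclareMathOperator{\Log}{Log}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Sharp endpoints for convex bases in the plane]{A continuum of sharp endpoint estimates for homothecy invariant convex bases in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $L(\log L)^\alpha$ is the sharp endpoint class for the maximal operator of some homothecy invariant collection of convex sets in $\R^2$ if and only if $\alpha=0$ or $\alpha\ge1$. Every $\alpha>1$ is attained by the rectangles oriented in a suitable lacunary set of directions of finite order. The reason is arithmetic: for an arbitrary set $J$ of positive integers, the halo function of the rectangles with slopes $2^{-j}$, $j\in J$, is determined up to a factor $\log\log u$ by how often the difference of two finite sets of integers can fall in $J$. We also show that the sharp endpoint for the Nagel--Stein--Wainger operator over line segments with slopes $2^{-j}$ is $L(\log L)^2/\log\log L$.
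\end{abstract}

\maketitle

\section{Introduction}

For a collection $\B$ of sets of positive finite measure in $\R^2$, the \emph{geometric maximal operator} $M_\B$ is given by
$$M_\B f(z)=\sup_{z\in R\in\B}\frac1{|R|}\int_R|f|\;.$$
We call $\B$ a \emph{convex basis} if it is nonempty, consists of convex sets, and is closed under translations and dilations. The squares give the Hardy--Littlewood maximal operator. The rectangles with sides parallel to the axes give the strong maximal operator. The rectangles whose longer side has slope $2^{-j}$ for some $j\ge1$ give the lacunary maximal operator.

All three operators are bounded on $L^p$ for $1<p\le\infty$. For the third this is due to Nagel, Stein, and Wainger \cite{nsw}, following work of C\'ordoba and Fefferman \cite{cf}; Sj\"ogren and Sj\"olin \cite{sjsj} extended it to lacunary sets of finite order. According to the dichotomy of Hagelstein and Stokolos \cite{hs}, the operator of any planar convex basis is bounded either for all $p>1$ or for no finite $p$. (Their proof builds on Bateman's work \cite{bateman}, which has since been revisited in \cite{hrs,klp}. We do not use these results.) The differences between convex density bases must therefore be sought close to $L^1$.

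The classical measure of this behavior is the \emph{halo function} \cite{guzman,hagelstein}
$$\phi_\B(u)=\sup_{0<|E|<\infty}\frac{|\{M_\B\chi_E>1/u\}|}{|E|}\;,\qquad u>1\;.$$
Logarithms will be to base $2$, and $\Log u=\log(4+u)$. We say that $M_\B$ has \emph{weak type} $\Phi$ if
$$|\{M_\B f>\lambda\}|\le C\int_{\R^2}\Phi(|f|/\lambda)\qquad\text{for all $f$ and all }\lambda>0\;.$$
If in addition $\phi_\B(u)\ge c\,\Phi(u)$ for large $u$, we call $\Phi$ the \emph{sharp endpoint} of $\B$. In that case $\phi_\B\approx\Phi$, and $\B$ satisfies the halo conjecture.

The squares have sharp endpoint $u$, and the rectangles parallel to the axes have sharp endpoint $u\Log u$ \cite{jmz}. Stokolos \cite{stok} proved that no translation invariant family of rectangles parallel to the axes in $\R^2$ behaves in any third way. This discreteness led Hagelstein and Stokolos \cite{hszyg} to conjecture that only integer powers of the logarithm occur for boxes parallel to the axes in $\R^n$; in $\R^3$, Martikainen \cite{mart} has recently found a family of such boxes with endpoint $L\log L\log\log L$. Much less is in the literature about rotated rectangles. Moonens \cite{moonens} showed that certain bases with lacunary directions differentiate no Orlicz class larger than $L\log L$. D'Aniello and Moonens \cite{dm} record as open the question of which classes $L(\log L)^l$ are differentiated by rectangles in a geometric sequence of directions.

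One is led to ask which sharp endpoints planar convex bases can have, and in particular whether they form a discrete family. We show that they do not, and we find all the powers of the logarithm that occur. For a nonempty set $J$ of positive integers and an integer $D\ge1$, let
$$\Omega_{J,D}=\left\{2^{-j_1}+\cdots+2^{-j_D}\,:\,j_1\in J,\ j_1<j_2<\cdots<j_D\right\}\;,$$
where $j_2,\dots,j_D$ are integers. Let $\B_{J,D}$ consist of all rectangles whose longer side has slope in $\Omega_{J,D}$.

\begin{thm}\label{t1}
Let $\alpha\ge0$. There is a convex basis in $\R^2$ with sharp endpoint $u(\Log u)^\alpha$ if and only if $\alpha=0$ or $\alpha\ge1$. More precisely:
\begin{enumerate}
\item[(a)] Every convex basis satisfies either $\phi_\B(u)\approx u$ or $\phi_\B(u)\gtrsim u\Log u$ for large $u$.
\item[(b)] Let $D\ge1$. Let $\omega(n)=n^2$, or let $\omega$ be any positive function on $[1,\infty)$ such that, for some $\varepsilon>0$, $\omega(n)/n^{1+\varepsilon}$ is nondecreasing and $\omega(n)/n^{2-\varepsilon}$ is nonincreasing. Then there is a set $J$ such that $\B_{J,D}$ has sharp endpoint $u(\Log u)^{D-1}\omega(\Log u)$.
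\end{enumerate}
\end{thm}

Thus already the subsequences of $\{2^{-j}\}$ produce every exponent in $(1,2]$. Since $\omega$ may oscillate, they also produce bases whose optimal Orlicz classes are incomparable. In the language of differentiation of integrals we obtain the following.

\begin{cor}\label{c1}
For every $\alpha>1$ there is a basis $\B=\B_{J,D}$ with these properties. It differentiates every function that is locally in $L(\log L)^\alpha$. If $\tilde\Phi$ is increasing, $\tilde\Phi(0)=0$, and $\liminf_{u\to\infty}\tilde\Phi(u)/(u(\Log u)^\alpha)=0$, then some $f\ge0$ with $f$ and $\tilde\Phi(f)$ locally integrable has upper derivative $+\infty$ a.e. Finally, $\|M_\B\|_{L^p\to L^p}\approx(p-1)^{-\alpha-1}$ for $1<p\le2$.
\end{cor}

Theorem \ref{t1} comes from a formula valid for every $J$. For finite sets $A,B\subset\Z$ and for $m\ge1$, put
$$e_J(A,B)=\#\{(a,b)\in A\times B: b-a\in J\}\;,\qquad \Psi_J(m)=\max_{\#A,\,\#B\le m}e_J(A,B)\;.$$
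The growth exponent of $\Psi_J$ is the combinatorial dimension, in the sense of Blei \cite{blei}, of the set $\{(a,b):b-a\in J\}$.

\begin{thm}\label{t2}
Let $\Phi_{J,D}(u)=u(\Log u)^{D-1}\Psi_J(\Log u)$.
\begin{enumerate}
\item[(i)] $M_{\B_{J,D}}$ has weak type $\Phi_{J,D}$.
\item[(ii)] $\phi_{\B_{J,D}}(u)\gtrsim\Phi_{J,D}(u)/\log\Log u$ for large $u$.
\item[(iii)] If $J$ contains arbitrarily long arithmetic progressions, then $\B_{J,D}$ has sharp endpoint $u(\Log u)^{D+1}$.
\end{enumerate}
\end{thm}

So the endpoint depends on the additive structure of the exponents $j$, and not simply on how fast the slopes decay. By \cite{gt}, the slopes $2^{-j}$ with $j$ prime have the same endpoint $L(\log L)^2$ as the full geometric sequence. If $J$ is the set of squares and some $m$-term progression contains $Q$ squares, then $\Psi_J(2m)\ge mQ$. Hence weak type $L(\log L)^{3/2+\varepsilon}$ for the slopes $2^{-k^2}$, for every $\varepsilon>0$, would give Rudin's conjectured bound on squares in progressions \cite{rudin} up to a factor $m^\varepsilon$.

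The method is precise enough to separate rectangles from line segments. Let $L_\theta f(z)$ be the supremum of the means of $|f|$ over segments of slope $\theta$ containing $z$. Halo functions and sharp endpoints are defined for such operators as before.

\begin{thm}\label{t3}
The operator $\sup_{j\ge1}L_{2^{-j}}$ has sharp endpoint
$$\frac{u(\Log u)^2}{\log\Log u}\;.$$
\end{thm}

The idea behind these results is that a thin rectangle of slope $2^{-j}$ can do better than the rectangles parallel to the axes only if $f$ oscillates horizontally at some scale $2^{-a}$ and vertically at a scale $2^{-b}$ with $b-a=j$. Near a typical point of its support, a function of height $2^m$ oscillates at only $O(m)$ scales in each variable, and this produces $\Psi_J(m)$. We make this precise with entropy and martingale inequalities. The comparison of a direction with its limit direction goes back to \cite{nsw}. Our test sets are defined by binary digits, as are the crystals of Stokolos \cite{stok}, and the proof of Theorem \ref{t1}(a) is an adaptation of his argument. A different count over grids of scales is used in \cite{mart}. The standard tools from harmonic analysis that we use may be found in \cite{stein}. We do not remove the factor $\log\Log u$ in Theorem \ref{t2}(ii) for general $J$, and we do not settle the halo conjecture for arbitrary convex bases.

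We prove Theorem \ref{t2} in Section \ref{s2}, Theorem \ref{t1} and its corollary in Section \ref{s3}, and Theorem \ref{t3} in Section \ref{s4}.

\section{Proof of Theorem \ref{t2}}\label{s2}

In this section implicit constants depend only on $D$. Write $\Psi=\Psi_J$. Taking unions of distant translates of a pair $(A,B)$, and cutting $A$ and $B$ into pieces, we see that
\begin{equation}\label{psi}
\frac mn\,\Psi(n)\lesssim\Psi(m)\lesssim\Big(\frac mn\Big)^2\Psi(n)\qquad(1\le n\le m)\;.
\end{equation}
In particular $m\lesssim\Psi(m)\le m^2$.

For $e\in\R^2$, let $\beta[e]$ be the uniform probability measure on the segment $[-e,e]$. Let $h[e]$ be the signed measure equal to $\beta[e]$ on $[0,e]$ and to $-\beta[e]$ on $[-e,0]$. Put $\Omega_{J,0}=\{0\}$. If $\theta=2^{-j_1}+\cdots+2^{-j_l}\in\Omega_{J,l}$ with $1\le l\le D$, its \emph{parent} is $\theta'=\theta-2^{-j_l}\in\Omega_{J,l-1}$. For $t>0$ define recursively
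$$\mu^0_t=h[(0,t)]\;,\qquad \mu^\theta_t=\mu^{\theta'}_t*h[2^{j_l}t(1,\theta')]\;.$$
Define $\nu^\theta_t$ in the same way with $\beta$ in place of $h$, so that $|\mu_t^\theta|\le\nu_t^\theta$. For $f\ge0$ and $\lambda>0$ set
$$I_\theta(f,\lambda)=\int_0^\infty\!\!\int_{\R^2}\frac{|\mu^\theta_t*f|^2}{\nu^\theta_t*f+\lambda}\,dz\,\frac{dt}t\;.$$

\begin{lem}\label{l1}
If $f$ has compact support, $m\ge1$, and $0\le f\le2^m\lambda$, then
$$\sum_{\theta\in\Omega_{J,l}}I_\theta(f,\lambda)\lesssim m^{l-1}\Psi(m)\|f\|_1\qquad(1\le l\le D)\;.$$
\end{lem}

\begin{proof}
We begin with $l=1$. Write $t=\tau2^{-b-1}$ with $1\le\tau<2$ and $b\in\Z$. It suffices to bound the sum over $j\in J$ and $b\in\Z$ for each fixed $\tau$, and by dilation we may take $\tau=1$. Put $a=b-j$. We may restrict to $|a|,|b|\le N$, provided our bounds do not depend on $N$.

Let $\mathcal F_{a,b}$ be the $\sigma$-algebra generated by the dyadic rectangles of size $2^{-a}\times2^{-b}$. Let $v=f+\lambda$, let $v_{a,b}$ be its conditional expectation with respect to $\mathcal F_{a,b}$, and let $d\pi=v\,dz$. The means of $v$ over the four quarters of such a rectangle can be written as
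$$v_{a,b}\,(1+\sigma p_{a,b}+\sigma'q_{a,b}+\sigma\sigma'r_{a,b})\;,\qquad\sigma,\sigma'=\pm1\;,$$
where $\sigma$ indicates the left or right half and $\sigma'$ the lower or upper half. At the center of the rectangle, the integrand in $I_{2^{-j}}$ equals $v_{a,b}r_{a,b}^2$. Averaging over translates of $f$, we are reduced to proving
\begin{equation}\label{dyadic}
\sum_{b-a\in J}\int r_{a,b}^2\,d\pi\lesssim\Psi(m)\|f\|_1\;.
\end{equation}

The entropy
$$F(a,b)=\int\Big(v_{a,b}\ln\frac{v_{a,b}}\lambda-v_{a,b}+\lambda\Big)dz$$
lies between $0$ and $(m+1)\|f\|_1$. Pinsker's inequality, applied on each rectangle, gives
\begin{align*}
F(a+1,b)-F(a,b)&\ge\tfrac12\int p_{a,b}^2\,d\pi\;,\\
F(a,b+1)-F(a,b)&\ge\tfrac12\int q_{a,b}^2\,d\pi\;,\\
F(a+1,b+1)-F(a+1,b)-F(a,b+1)+F(a,b)&\ge\tfrac12\int(r_{a,b}-p_{a,b}q_{a,b})^2d\pi\;.
\end{align*}
For the last line we compare the distribution $\frac14(1+\sigma p+\sigma'q+\sigma\sigma'r)$ with the product of its marginals. Its left side telescopes, so its sum over all $(a,b)$ is $O(m\|f\|_1)$. We may therefore replace $r_{a,b}$ by $p_{a,b}q_{a,b}$ in \eqref{dyadic}.

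With respect to $\pi$, the function $p_{a,b}$ is the conditional expectation of the sign $\sigma$ given $\mathcal F_{a,b}$. So $p_{a,b}$ is a $\pi$-martingale in $b$, and likewise $q_{a,b}$ is a $\pi$-martingale in $a$. Define
$$\xi_a=p_{a,N}^2\;,\qquad\zeta_b=\max_aq_{a,b}^2\;,\qquad\Xi=\sum_a\xi_a\;,\qquad Z=\sum_b\zeta_b\;.$$
Jensen's inequality gives $\int p_{a,b}^2q_{a,b}^2\,d\pi\le\int\xi_a\zeta_b\,d\pi$. The first two entropy inequalities and Doob's inequality give
\begin{equation}\label{first}
\int(\Xi+Z)\,d\pi\lesssim m\|f\|_1\;.
\end{equation}

We claim that, wherever $\Xi\le100m$,
\begin{equation}\label{bilinear}
\sum_{b-a\in J}\xi_a\zeta_b\lesssim\frac{\Psi(m)}m\,(\Xi+Z)\;.
\end{equation}
If $\Xi,Z\le1$, the left side is at most $\Xi Z\le\Xi$. Otherwise, note that $0\le\xi_a,\zeta_b\le1$ and that a bilinear form is maximized at extreme points. Thus the left side is at most $e_J(A,B)$ for some sets with $\#A\le\lceil\Xi\rceil$ and $\#B\le\lceil Z\rceil$. Now \eqref{bilinear} follows from \eqref{psi}, after cutting $B$ into pieces of size about $m$ if $Z>m$. By \eqref{first} and \eqref{bilinear}, it remains only to show that
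\begin{equation}\label{tail}
\int_{\{\Xi>100m\}}\Xi Z\,d\pi\lesssim\|f\|_1\;.
\end{equation}

Crude bounds with respect to Lebesgue measure suffice here. We have $|q_{a,b}|\le\lambda^{-1}M_x(\Delta_bf)$, where $\Delta_b$ is the dyadic martingale difference in $y$ and $M_x$ is the dyadic maximal operator in $x$. The Fefferman--Stein inequality and the square function inequality in $L^4$ yield
$$\int Z^2dz\lesssim\lambda^{-4}\|f\|_4^4\le2^{3m}\|f\|_1/\lambda\;.$$
Next, since $\frac12(\sqrt{1+p}+\sqrt{1-p})\le e^{-p^2/8}$, the sequence
$$v_{a,N}^{1/2}\exp\Big(\tfrac18\sum_{a'<a}\xi_{a'}\Big)$$
is a supermartingale in $a$ for Lebesgue measure. Start it at the first $a$ for which $\sum_{a'\le a}\xi_{a'}>1$. Using $\lambda\le v\le2^{m+1}\lambda$ and \eqref{first}, we get
$$\int_{\{\Xi>1\}}e^{\Xi/8}dz\lesssim2^{m/2}|\{\Xi>1\}|\lesssim m2^{m/2}\|f\|_1/\lambda\;.$$
Hence $\int_{\{\Xi>100m\}}\Xi^2dz\lesssim e^{-6m}m2^{m/2}\|f\|_1/\lambda$. As $d\pi\le2^{m+1}\lambda\,dz$, the Cauchy--Schwarz inequality gives \eqref{tail}. This settles the case $l=1$.

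The passage from $l-1$ to $l$ follows from the inequality
\begin{equation}\label{onepar}
\sum_{i\in\Z}\int\frac{|h[2^ie]*d|^2}{\beta[2^ie]*w+\lambda}\lesssim m\int\frac{d^2}{w+\lambda}\qquad(|d|\le w\le2^m\lambda)\;,
\end{equation}
applied with $d=\mu^{\theta'}_t*f$, $w=\nu^{\theta'}_t*f$ and $e=t(1,\theta')$. To prove \eqref{onepar}, work on a line parallel to $e$ and average over translated dyadic grids. Write $v=w+\lambda$, and let $(d_I\pm\dot d_I,\,v_I\pm\dot v_I)$ be the means of $(d,v)$ over the halves of a dyadic interval $I$. We must show that $\sum_I|I|\,\dot d_I^2/v_I\lesssim m\int d^2/v$.

Put $\gamma=1-\frac1{2m}$ and $G(d,v)=d^2v^{-\gamma}$. The second derivative of $G$ in the direction $(\dot d,\dot v)$ is
$$2v^{-\gamma}\Big(\dot d-\gamma\frac{d\dot v}v\Big)^2+\gamma(1-\gamma)v^{-\gamma}\Big(\frac{d\dot v}v\Big)^2\gtrsim\frac{v^{-\gamma}\dot d^2}m\;.$$
So the mean of the values of $G$ on the two halves of $I$ exceeds $G(d_I,v_I)$ by at least $cm^{-1}v_I^{-\gamma}\dot d_I^2$. Summing over $I$ gives $\sum_I|I|v_I^{-\gamma}\dot d_I^2\lesssim m\int G(d,v)$. This is the desired bound, because $v^{-\gamma}\approx\lambda^{1-\gamma}/v$ for $\lambda\le v\le2^{m+1}\lambda$.
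\end{proof}

Let $P_\theta$ be the maximal operator over parallelograms with two vertical sides and two sides of slope $\theta$. Thus $P_0$ is the strong maximal operator. The next lemma shows that $I_\theta$ controls all that $P_\theta$ gains over $P_{\theta'}$. Its statements about $\tilde g$ are needed only for Theorem \ref{t3}.

\begin{lem}\label{l2}
There is a constant $K$ with the following property. Let $\theta\in\Omega_{J,l}$ with $1\le l\le D$, let $f\ge0$ be bounded with compact support, let $\lambda>0$, and let $\Lambda'\ge2K\lambda$. Then there are $g,\tilde g\ge0$ with
$$\|g\|_1\lesssim I_\theta(f,\lambda)\;,\qquad\|\tilde g\|_1\lesssim\frac{I_\theta(f,\lambda)}{\log(\Lambda'/K\lambda)}\;,$$
such that, for a.e.\ $z$ with $P_{\theta'}f(z)\le\lambda/2$,
$$P_\theta f(z)\lesssim\lambda+L_\theta g(z)\qquad\text{and}\qquad\fint_If\lesssim\Lambda'+\fint_{3I}\tilde g$$
for every segment $I$ of slope $\theta$ containing $z$.
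\end{lem}

\begin{proof}
We use the coordinates $X=2^{-j_l}x$, $Y=y-\theta x$; the Jacobian affects both sides of each inequality equally. Slope $\theta$ becomes horizontal and slope $\theta'$ becomes $-1$. A rectangle parallel to the new axes whose height is at least its width lies in a parallelogram of $P_{\theta'}$ of at most twice the area. So if $P_{\theta'}f(z)\le\lambda/2$, then $f$ has mean at most $\lambda$ on every such rectangle containing $z$. In particular $z$ is outside the bounded open set $O$ where the Hardy--Littlewood maximal function of $f$ over squares exceeds $\lambda$.

Take a Whitney decomposition of $O$ into squares $Q=S_Q\times S'_Q$ of side $s_Q$, such that $100s_Q\le\operatorname{dist}(Q,O^c)\lesssim s_Q$ and the squares $20Q$ have bounded overlap. Then
\begin{equation}\label{whit}
\int_{20Q}f\lesssim\lambda s_Q^2\;.
\end{equation}

\emph{Step 1: the kernels.} In the new coordinates, $\mu^\theta_t$ is the dilate by $t$ of
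$$\mu=h[(0,1)]*h[(c'_1,-c_1)]*\cdots*h[(c'_l,-c_l)]\;,\qquad 0<c'_i\le1\le c_i<2\;,$$
and $\nu^\theta_t$ is the dilate of the corresponding measure $\nu$. Let $\sharp$ denote the reflection $X\mapsto-X$, and put $\bar\mu=\mu*\mu^\sharp$ and $\bar\nu=\nu*\nu^\sharp$. These measures are even in $X$ and are supported in $[-R,R]^2$ with $R=4D+2$. Subscripts $t$ will denote dilates. By Cauchy--Schwarz, convolution with $\mu_t^\sharp$ and $\nu_t^\sharp$ does not increase the integral defining $I_\theta$. Hence the numbers
$$I_Q=\int_0^\infty\!\!\int_{20Q}\frac{|\bar\mu_t*f|^2}{\bar\nu_t*f+\lambda}\,dX\,dY\frac{dt}t$$
satisfy $\sum_QI_Q\lesssim I_\theta(f,\lambda)$.

Let $k$ and $n$ be the $Y$-marginals of $\bar\mu$ and $\bar\nu$. Then $|k|\le n\le1$ and $\int k=0$. Also $\int_0^\infty|\hat k(\xi)|^2d\xi/\xi\approx1$, uniformly in the $c_i$ by compactness. Calder\'on's formula therefore gives, for $H,\psi\in L^2(\R)$ and $t_0>0$,
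\begin{equation}\label{calderon}
\int H\psi=c\int_0^{t_0}\!\!\int(k_t*H)(k_t*\psi)\,dY\frac{dt}t+\int(\Gamma_{t_0}*H)\,\psi\;.
\end{equation}
Here $c\approx1$, $|\Gamma|\lesssim1$, and $\Gamma$ is supported in $[-2R,2R]$.

\emph{Step 2: a test function.} Fix $Q$, and write $s=s_Q$, $S=S_Q$, $S'=S'_Q$. Choose a smooth function $\chi$ supported in $2S$, with $0\le\chi\le1/s$, $\chi=1/s$ on $S$, and $|\chi''|\lesssim s^{-3}$. Put
$$H(Y)=\int\chi(X)f(X,Y)\,dX\;,\qquad\Lambda=K\lambda\;.$$
Let $M$ be the uncentered maximal operator on $\R$. By \eqref{whit}, $\int_{5S'}H\lesssim\lambda s$. So, if $K$ is large, there are points $Y_-$ and $Y_+$ in the two components of $3S'\setminus S'$ at which $M(H\chi_{5S'})\le\Lambda$. Define
$$H_Q=H\chi_{[Y_-,Y_+]}\;,\qquad\psi=\log^+(MH_Q/\Lambda)\;,\qquad T=\int H\psi\;.$$
The choice of $Y_\pm$ ensures that $\psi$ vanishes outside $[Y_-,Y_+]$. Thus $T=\int H_Q\psi<\infty$. Integrating the inequality $\tau|\{MH_Q>\tau\}|\le2\int_{\{MH_Q>\tau\}}H_Q$ against $d\tau/\tau$ over $\tau>\Lambda$ gives
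\begin{equation}\label{T}
\Lambda\int\psi\lesssim\Lambda\int(2^\psi-1)=\int(MH_Q-\Lambda)_+\lesssim T\;.
\end{equation}

\emph{Step 3: we show that $sT\lesssim I_Q$.} The constants in this step are independent of $K$. Take $t_0=s/(10R)$, and for $t\le t_0$ and $Y\in4S'$ put
$$D_t(Y)=\int\chi(X)(\bar\mu_t*f)(X,Y)\,dX\;,\qquad U_t(Y)=\int\chi(X)(\bar\nu_t*f+\lambda)(X,Y)\,dX\;.$$
Move the convolution in $X$ onto $\chi$. Since $\bar\mu$ and $\bar\nu$ are even in $X$, only the second differences of $\chi$ appear in the error, and these are $O(t^2s^{-3})$. With $n_t\le1/t$ and \eqref{whit} we obtain
\begin{equation}\label{comm}
D_t=k_t*H+O(\lambda t/s)\;,\qquad U_t=n_t*H+O(\lambda)\;.
\end{equation}

Suppose $k_t*\psi(Y)\ne0$. Then $Y\in4S'$, and the interval $V=[Y-Rt,Y+Rt]$ meets $[Y_-,Y_+]$. Either $V\subset[Y_-,Y_+]$, or $V$ contains one of $Y_\pm$ and so $\fint_VH\le\Lambda$. In both cases $U_t(Y)\lesssim\Lambda+\fint_VH_Q$. Let $i\ge0$ be the least integer with $\fint_VH_Q\le2^{i+1}\Lambda$. Then $U_t(Y)\lesssim2^i\Lambda$, and $\psi\ge i$ on $V$. Since $\int k=0$, it follows that $k_t*\psi(Y)=k_t*(\psi-i)_+(Y)$. By Plancherel's theorem and \eqref{T},
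$$\int_0^{t_0}\!\!\int U_t\,|k_t*\psi|^2\,dY\frac{dt}t\lesssim\sum_{i\ge0}2^i\Lambda\int(\psi-i)_+^2\lesssim\Lambda\int(2^\psi-1)\lesssim T\;.$$
On the other hand, Cauchy--Schwarz in $X$ gives
$$\int_0^{t_0}\!\!\int_{4S'}\frac{D_t^2}{U_t}\,dY\frac{dt}t\le\frac{I_Q}s\;.$$
Finally, $|\Gamma_{t_0}*H|\lesssim\lambda$ on $3S'$ by \eqref{whit}. Substituting \eqref{comm} into \eqref{calderon} and using these bounds, we find
$$T\lesssim(I_Q/s)^{1/2}T^{1/2}+\lambda\int\psi\lesssim(I_Q/s)^{1/2}T^{1/2}+T/K\;.$$
We now fix $K$ large enough to absorb the last term. This proves $sT\lesssim I_Q$.

\emph{Step 4: conclusion.} Define
$$g=\sum_Q\chi_{S_Q}(X)\,(MH_Q(Y)-\Lambda)_+\;,\qquad\tilde g=\sum_Q\chi_{S_Q}(X)\,(H_Q(Y)-\Lambda')_+\;.$$
The bound for $\|g\|_1$ follows from \eqref{T} and Step 3. The bound for $\|\tilde g\|_1$ follows from Step 3, since $\psi\ge\log(\Lambda'/\Lambda)$ a.e.\ on $\{H_Q>\Lambda'\}$.

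Let $z=(X_0,Y_0)\notin O$ lie in a rectangle $I\times I'$ with $|I'|<|I|$. Any Whitney square $Q$ that meets this rectangle has $s_Q\le|I|/50$, so $S_Q\subset3I$. Using \eqref{whit} when $|I'|\ge s_Q$, and the bound $s_Q|I'|MH_Q(Y_0)$ otherwise, we get
$$\int_{Q\cap(I\times I')}f\lesssim\Lambda s_Q\min(s_Q,|I'|)+s_Q|I'|\,(MH_Q(Y_0)-\Lambda)_+\;.$$
Moreover $s_Q\min(s_Q,|I'|)\le|Q\cap(3I\times3I')|$, and $f\le\lambda$ a.e.\ outside $O$. Summing over $Q$ gives
$$\fint_{I\times I'}f\lesssim\Lambda+\fint_{3I}g(X,Y_0)\,dX\;,$$
which is the first pointwise estimate. Similarly, for a.e.\ $Y_0$, the integral of $f$ over the segment $I\times\{Y_0\}$ is at most $\lambda|I|+\sum s_QH_Q(Y_0)$, the sum being over the squares that meet the segment. Their sides $S_Q$ are disjoint subintervals of $3I$, and the second estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(i)]
Let $\mathcal P_l=\sup_{\theta\in\Omega_{J,l}}P_\theta$. Clearly $M_{\B_{J,D}}\lesssim\mathcal P_D$. By \cite{jmz}, $\mathcal P_0$ has weak type $u\Log u\lesssim\Phi_{J,1}(u)$. We show by induction that $\mathcal P_l$ has weak type $\Phi_{J,l}$ for $l\ge1$.

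By monotone convergence we may assume that $f\ge0$ is bounded with compact support. Discarding $f\chi_{\{f\le\lambda\}}$ changes $\mathcal P_lf$ by at most $\lambda$, so we may also assume that $f=\sum_{k\ge0}f_k$, where
\begin{equation}\label{fk}
f_0=f\chi_{\{\lambda<f\le2\lambda\}}\;,\qquad f_k=f\chi_{\{2^{2^{k-1}}\lambda<f\le2^{2^k}\lambda\}}\quad(k\ge1)\;.
\end{equation}
Each $L_\theta$ has weak type $(1,1)$, so Lemma \ref{l2} gives
$$|\{\mathcal P_lf>C\lambda\}|\le|\{\mathcal P_{l-1}f>\lambda/2\}|+\frac C\lambda\sum_{\theta\in\Omega_{J,l}}I_\theta(f,\lambda)\;.$$
By Cauchy--Schwarz, $I_\theta(f,\lambda)\le\sum_kI_\theta(f_k,2^{-k-1}\lambda)$. Apply Lemma \ref{l1} to $f_k$ with $m=2^k+k+1$, which is comparable to $\Log(f/\lambda)$ where $f_k\ne0$. This shows that the last term above is $O(\int\Phi_{J,l}(f/\lambda))$. Since $\Phi_{J,l}$ is doubling, the induction is complete.
\end{proof}

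We turn to the lower bounds.

\begin{lem}\label{l3}
Let $A,B\subset\Z$ be finite and nonempty, let $\ell\ge1$ be an integer, and let $\Theta\subset\Omega_{J,D}$ satisfy $\#\Theta\le2^\ell$. For $\theta=2^{-j_1}+\cdots+2^{-j_D}\in\Theta$ put
$$r(\theta)=\#\{b\in B:\ b-j_i\in A\text{ for }i=1,\dots,D\}\;.$$
Given any $u_1$, there is a set $F$ of positive finite measure such that, whenever $2^{C(\#A+\#B)}\le u\le u_1$,
\begin{align}
|\{M_{\B_{J,D}}\chi_F>c/u\}|&\gtrsim u|F|\sum_{\theta\in\Theta}(r(\theta)-\ell)_+\;,\label{low1}\\
|\{\sup_{\theta\in\Theta}L_\theta\chi_F>1/u\}|&\gtrsim u|F|\cdot\#\{\theta\in\Theta:r(\theta)>\ell\}\;.\label{low2}
\end{align}
\end{lem}

\begin{proof}
Translating $A$ and $B$ together, we may assume that $\min B\ge0$. Let $\kappa$ be the least integer with $2^\kappa\ge2(D+1)$. Let $E$ be the set of $(x,y)$ such that the fractional parts of $-2^ax$, for $a\in A$, and of $2^by$, for $b\in B$, are all less than $2^{-\kappa}$. Choose a power of two $T\ge1$ such that $2^aT$ and $\theta T$ are integers for all $a\in A$ and $\theta\in\Theta$. Then $E$ has period $T$ in $x$ and period $1$ in $y$. It is defined by the vanishing of at most $\kappa(\#A+\#B)$ binary digits, so its density $\rho$ is at least $2^{-\kappa(\#A+\#B)}$.

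We let $F$ be the part of $E\cap\{0\le x\le T\}$ with $|y|$ below a very large bound depending on $u_1$. Boundary effects are then negligible, and we may compute all measures per unit length in $y$. In this sense $|F|=\rho T$.

The function
$$H_\theta(\eta)=\frac1{\rho T}\int_0^T\chi_E(x,\eta+\theta x)\,dx$$
has period $1$ and mean $1$. If $(x,\eta+\theta x)=(x,y)\in E$ and $b$ is counted by $r(\theta)$, then $2^b\eta=2^by-\sum_i2^{b-j_i}x$ has fractional part less than $1/2$. Thus $H_\theta$ is supported on a subset of $[0,1)$ of measure $2^{-r(\theta)}$, and so
\begin{equation}\label{conc}
\int_{[0,1)\cap\{H_\theta>2^i\}}H_\theta\ge\frac12\qquad\text{for integers }i<r(\theta)\;.
\end{equation}

For $i\ge\ell$, let $G_{\theta,i}$ be the union of the maximal dyadic subintervals of $[0,1)$ on which the mean of $H_\theta$ exceeds $2^i$. Then $|G_{\theta,i}|\le2^{-i}$. By \eqref{conc}, $|G_{\theta,i}|\ge2^{-i-2}$ when $i<r(\theta)$. Choose the integer $q\ge0$ with $2^q\le u\rho<2^{q+1}$, and put
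$$W_{\theta,i}=\{(x,y):\ 2^{i+q-1}T<x\le2^{i+q}T,\ \ y-\theta x\in G_{\theta,i}+\Z\}\;.$$
Each point of $W_{\theta,i}$ lies in a parallelogram $\{0\le x\le2^{i+q}T,\ y-\theta x\in I\}$, with $|I|\le1$, on which the mean of $\chi_F$ exceeds $\rho2^{-q}\ge1/u$. This parallelogram is contained in a member of $\B_{J,D}$ of comparable area.

Sets $W_{\theta,i}$ with different $i$ lie in disjoint vertical strips. In a given strip, the sets belonging to two slopes $\theta\ne\tilde\theta$ are independent, because $(\theta-\tilde\theta)T$ is a nonzero integer. As $\sum_\theta|G_{\theta,i}|\le1$, inclusion--exclusion shows that they together fill a proportion at least $\frac12\sum_\theta|G_{\theta,i}|$ of the strip. Hence
$$\Big|\bigcup_{\theta,i}W_{\theta,i}\Big|\gtrsim2^qT\sum_\theta\sum_{i\ge\ell}2^i|G_{\theta,i}|\;.$$
Since $2^qT\approx u|F|$, this proves \eqref{low1}.

For \eqref{low2}, repeat the argument with $G_{\theta,i}=[0,1)\cap\{2^i<H_\theta\le2^{i+1}\}$ and with segments in place of parallelograms. By \eqref{conc}, we now have $\sum_{i\ge\ell}2^i|G_{\theta,i}|\ge\frac14$ whenever $r(\theta)>\ell$.
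\end{proof}

For a large integer $m$, put $\ell=\lceil(D+1)\log m\rceil$. We call a pair $(A,B)$ \emph{$m$-admissible} if there is a progression $S=\{0,d,\dots,\ell d\}$, with $d\ge1$, such that $\#(A+S)\le m$ and $\#(B+S)\le m$.

\begin{lem}\label{l4}
Let $(A,B)$ be $m$-admissible. Given $u_1$, there is a set $F$ of positive finite measure such that
$$|\{M_{\B_{J,D}}\chi_F>c/u\}|\gtrsim u|F|\,m^{D-1}e_J(A,B)\qquad(2^{Cm}\le u\le u_1)\;.$$
\end{lem}

\begin{proof}
Let $A_1=A$. For $2\le i\le D$, let $A_i$ be an $m$-term progression with difference $d$ lying entirely to the left of $A_{i-1}$. Any $b\in B$ and $a_i\in A_i$ with $b-a_1\in J$ determine a slope $\theta=\sum_i2^{a_i-b}\in\Omega_{J,D}$. Let $\Theta$ be the set of these slopes, so that $\#\Theta\le m^{D+1}\le2^\ell$. Let $B_\theta$ be the set of those $b$ that give rise to $\theta$. Then $\sum_\theta\#B_\theta=m^{D-1}e_J(A,B)$.

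Apply Lemma \ref{l3} to the sets $(A_1\cup\cdots\cup A_D)+S$ and $B+S$, which have $O(m)$ elements. For these sets, $r(\theta)\ge\#(B_\theta+S)\ge\#B_\theta+\ell$ for every $\theta\in\Theta$. The lemma now follows from \eqref{low1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(ii) and (iii)]
Given a large $u$, we apply Lemma \ref{l4} with $m\approx\Log u$.

For (ii), let $(A_0,B_0)$ attain $\Psi(n)$, where $n=m/(2\ell+1)$. Take $d$ larger than the diameters of $A_0$ and $B_0$. The pair $(A_0+S,B_0+S)$ is $m$-admissible, and by \eqref{psi}
$$e_J(A_0+S,B_0+S)\ge\ell\,\Psi(n)\gtrsim\Psi(m)/\log m\;.$$

For (iii), suppose that $J$ contains $j_0+id$ for $0\le i\le m$. The sets $A=\{-id:0\le i<m/2\}$ and $B=\{j_0+id:0\le i<m/2\}$ form an $m$-admissible pair with $e_J(A,B)\ge m^2/4$. The matching upper bound is (i).
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

To avoid the loss in Theorem \ref{t2}(ii), we need sets $J$ for which $\Psi_J$ has prescribed growth and is essentially attained by admissible pairs. In this section constants may also depend on $\omega$.

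\begin{lem}\label{l5}
Suppose that $\omega(n)/n^{1+\varepsilon}$ is nondecreasing and $\omega(n)/n^{2-\varepsilon}$ is nonincreasing. There is a set $J$ such that $\Psi_J(n)\lesssim\omega(n)$ for all $n$, and such that for every large $m$ some $m$-admissible pair satisfies $e_J(A,B)\gtrsim\omega(m)$.
\end{lem}

\begin{proof}
We may assume $\omega(1)=1$, so that $n^{1+\varepsilon}\le\omega(n)\le n^{2-\varepsilon}$. Write $[s]=\{1,\dots,s\}$.

\emph{Step 1: random graphs.} For large $k$, put $s=k^2$ and $p_k=\omega(2^k)/4^k\le2^{-\varepsilon k}$. Let $V_k$ and $W_k$ be disjoint sets, each with $\lfloor2^k/s\rfloor$ elements. Form a bipartite graph $G_k$ by joining each pair $(v,w)\in V_k\times W_k$ independently with probability $p_ks$. Give each edge an independent uniform label $i(v,w)\in[s]$. For $X\subset V_k\times[s]$ and $Y\subset W_k\times[2s]$, let $e(X,Y)$ count the pairs $((v,r),(w,r'))\in X\times Y$ such that $vw$ is an edge and $r'-r=i(v,w)$.

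With probability tending to $1$ as $k\to\infty$, the following statements hold, and they also hold with $V_k$ and $W_k$ interchanged. Here $N=\#X+\#Y$.
\begin{enumerate}
\item[(1)] $G_k$ has at least $c\,\omega(2^k)/s$ edges.
\item[(2)] $e(X,Y)\le6p_k\#X\#Y+4k^3N$ for all $X,Y$.
\item[(3)] $e(X,Y)\le CN$ whenever $N\le2^{\varepsilon k/8}$.
\end{enumerate}

Statement (1) follows from Chebyshev's inequality. For (2), observe that $e(X,Y)/s$ is a sum of independent variables in $[0,1]$ whose mean is at most $p_k\#X\#Y/s$. By Chernoff's bound, (2) fails for a given pair with probability at most $2^{-4kN}$. There are at most $(3\cdot2^k)^N$ pairs of total size $N$, so a union bound applies.

For (3), put $C'=\lceil6/\varepsilon\rceil$. If $N\le2^{\varepsilon k/8}$, the probability that some $N$ vertices of $G_k$ span $C'N$ edges is at most $2^{(k+1)N}(N^2p_ks)^{C'N}\le2^{-kN}$. So we may assume this happens for no such $N$. Recall that if all subgraphs of a finite graph have average degree at most $\Delta$, then its edges can be oriented with all out-degrees at most $\Delta$: repeatedly remove a vertex of least degree. Orient in this way, with $\Delta=2C'$, the part of $G_k$ lying under $X$ and $Y$. An element of $X\cup Y$ belongs to at most one counted pair over each edge of $G_k$, and (3) follows.

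Fix such a graph $G_k$ for every $k\ge k_0$.

\emph{Step 2: the set $J$.} Form a sequence of positive integers by listing, for $k=k_0,k_0+1,\dots$ in turn, a number $d_k$, then numbers $x_v$ for $v\in V_k$, then numbers $y_w$ for $w\in W_k$. We require each term listed at stage $k$ to exceed $2^{k^2}$ times its predecessor. Let
$$J_k=\{x_v+y_w+i(v,w)d_k:\ vw\text{ is an edge of }G_k\}\;,\qquad J=\bigcup_kJ_k\;.$$

Given a large $m$, choose $k$ with $3\cdot2^k\le m<6\cdot2^k$, and put
$$A=\{-x_v+rd_k:v\in V_k,\ r\in[s]\}\;,\qquad B=\{y_w+r'd_k:w\in W_k,\ r'\in[2s]\}\;.$$
Since $\ell\le s$, this pair is $m$-admissible with $d=d_k$. Each edge of $G_k$ contributes $s$ to $e_J(A,B)$, so (1) gives $e_J(A,B)\gtrsim\omega(m)$.

\emph{Step 3: reduction of the upper bound to the graphs $G_k$.} Let $\#A,\#B\le n$ with $n$ large, and put $L=\log(2n)$. The stages with $2^k\le n^{\varepsilon/4}$ contribute at most $n\sum\#J_k\lesssim n^{1+\varepsilon/2}$ to $e_J(A,B)$. We discard them. For the remaining stages $2^{k^2}>20nk^2$, which implies:
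\begin{enumerate}
\item[($*$)] The remaining terms of our sequence satisfy no nontrivial integer relation in which the terms of stage $k$ have coefficients at most $10nk^2$ in absolute value.
\end{enumerate}

Consider the bipartite graph on $A\sqcup B$ whose edges are the pairs $(a,b)$ with $b-a$ in one of the remaining sets $J_k$. Each edge determines $k$, $v$ and $w$. Around a cycle, the alternating sum of the differences $b-a$ vanishes. By ($*$), every $x_v$ has total coefficient zero in this sum. Hence there is a map $\Pi$ from $A\sqcup B$ to the free abelian group with basis $\{\mathbf e_v\}$ such that $\Pi(b)-\Pi(a)=\mathbf e_v$ along every edge.

Any $N$ points of an integer lattice span at most $\frac12N\log N$ unit edges. Indeed, a hyperplane perpendicular to a coordinate axis splits them into nonempty parts of sizes $N_1\le N_2$ joined by at most $N_1$ edges, and induction applies. So we can orient the unit edges spanned by the image of $\Pi$ with all out-degrees at most $L$. For a vertex $c\in A\sqcup B$, let $V(c)$ be the set of $v$ such that an edge parallel to $\mathbf e_v$ leaves $\Pi(c)$. Then $\#V(c)\le L$, and every edge $(a,b)$ has $v\in V(a)\cup V(b)$. In the same way we obtain lists $W(c)$ for the parameter $w$.

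An edge is determined by $v$, $w$ and one of its endpoints. So at most $2nL^2$ edges have $v$ and $w$ in the lists of the same endpoint. By symmetry, it remains to count the edges with $v\in V(a)$ and $w\in W(b)$.

For each $k$, partition $\Z$ into progressions $P=\{\sigma+d_k,\dots,\sigma+sd_k\}$, and define
\begin{align*}
X_P&=\{(v,r)\in V_k\times[s]:\ a=\sigma+rd_k-x_v\in A,\ v\in V(a)\}\;,\\
Y_P&=\{(w,r')\in W_k\times[2s]:\ b=\sigma+r'd_k+y_w\in B,\ w\in W(b)\}\;.
\end{align*}
Each edge that remains is counted by $e(X_P,Y_P)$ for the progression $P$ containing $a+x_v$. We have
\begin{equation}\label{lists}
\sum_{k,P}\#X_P\le nL\;,\qquad\sum_{k,P}\#Y_P\le2nL\;.
\end{equation}
By ($*$), distinct elements of $X_P$ give distinct $a$, and likewise for $Y_P$. So $\#X_P+\#Y_P\le2n$. We use (3) when $2n\le2^{\varepsilon k/8}$. Otherwise $k\lesssim L$, and we use (2). The number of remaining edges is therefore
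$$\lesssim nL^4+\sum_kp_k\Sigma_k\;,\qquad\text{where }\ \Sigma_k=\sum_P\#X_P\,\#Y_P\;.$$
Clearly $nL^4\lesssim\omega(n)$.

\emph{Step 4: the sums $\Sigma_k$.} By ($*$), a pair $(a,b)$ arises from at most one $P$ at stage $k$, and so $\Sigma_k\le n^2$. The stages with $2^k\ge n$ thus contribute at most $n^2\sum_{2^k\ge n}\omega(2^k)4^{-k}\lesssim\omega(n)$.

Since $\#X_P\le2^k$, \eqref{lists} gives $\Sigma_k\le2^{k+1}nL$. The stages with $2^k\le n^{2/3}$ thus contribute $O(Ln^{-\varepsilon/3}\omega(n))$.

Finally, let $n^{2/3}<2^k<n$. We claim that $\Sigma_k\lesssim2^kn$. By \eqref{lists}, the progressions with $\#X_P\le2^k/L$ contribute at most $2^{k+1}n$, and there are at most $n^{1/3}L^2$ others. Let $A_P\subset A$ be the set of those $a$ that arise from $X_P$. If $P\ne P'$ and $a\in A_P\cap A_{P'}$, then $a+x_v\in P$ and $a+x_{v'}\in P'$ for some $v\ne v'$. By ($*$), the pair $(v,v')$ is determined by $P$ and $P'$. Hence $\#(A_P\cap A_{P'})\le s\le L^2$. Summing over the progressions with $\#X_P>2^k/L$, we get
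$$\sum\#X_P=\sum\#A_P\le n+(n^{1/3}L^2)^2L^2\lesssim n\;.$$
As $\#Y_P\le2^{k+1}$, the claim follows. These stages therefore contribute $O(n\sum_{2^k<n}\omega(2^k)2^{-k})=O(\omega(n))$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For $\omega(n)=n^2$, part (b) is Theorem \ref{t2}(iii). For the other functions $\omega$, take $J$ from Lemma \ref{l5} and combine Theorem \ref{t2}(i) with Lemma \ref{l4}. Taking $\omega(n)=n^{\alpha-D+1}$, where $D<\alpha\le D+1$, we obtain every exponent $\alpha>1$. The squares and the rectangles parallel to the axes give $\alpha=0$ and $\alpha=1$. Part (a) excludes $0<\alpha<1$, and it remains to prove it.

Every convex basis has $\phi_\B(u)\gtrsim u$, as one sees by taking $E$ to be a subset of a member of $\B$. If $(\operatorname{diam}S)^2/|S|$ is bounded on $\B$, then $M_\B$ is dominated by a multiple of the Hardy--Littlewood maximal operator, and $\phi_\B(u)\approx u$.

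Suppose this ratio is unbounded. Choose a sequence along which it tends to infinity and the directions of the diameters converge, and rotate the limit direction to the horizontal. After dilation, $\B$ then contains sets with horizontal extent $X$ and vertical extent $1/X$ for arbitrarily large $X$. Given $m$, choose such sets $S_1,\dots,S_m$ successively, with each $X_{l+1}$ very large in terms of $m$ and $S_1,\dots,S_l$. Choose powers of two $p_l\in[16X_l,32X_l)$ and $q_l\in[16/X_l,32/X_l)$. Let $E$ be the set on which $x/p_i$ and $y/q_i$ have fractional part less than $1/2$ for all $i\le m$. These $2m$ conditions are independent, so $E$ has density $4^{-m}$.

Fix $l$. Let $C_l$ be the set defined by the $m+1$ conditions on $x/p_i$ with $i\ge l$ and on $y/q_i$ with $i\le l$. The other $m-1$ conditions hold on a proportion at least $2^{-m}$ of every translate of $S_l$. Indeed, the length of the vertical section of $S_l$ is a concave function of $x$, so the conditions on $x$ are equidistributed up to an error $O(p_{l-1}/X_l)$. The conditions on $y$ are equidistributed up to an error $O(q_{l+1}X_l/|S_l|)$. Both errors are as small as we please.

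The set $C_l$ is a union of rectangles of size $p_l/2\times q_l/2$. At least half of each of these is covered by translates of $S_l$ contained in it, and $M_\B\chi_E\ge2^{-m}$ on those translates. Now $C_l$ has density $2^{-m-1}$, while $C_l\cap C_{l'}$ has density $2^{-m-1-|l-l'|}$. Letting $l$ run over the multiples of $4$, we see that $\{M_\B\chi_E\ge2^{-m}\}$ contains a set of density at least $cm2^{-m}$. Restricting $E$ to a large square gives $\phi_\B(2^{m+1})\gtrsim m2^m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Let $\B$ be the basis just constructed for the exponent $\alpha$, and let $\Phi(u)=u(\Log u)^\alpha$. The first assertion follows from the weak type estimate by approximation with continuous functions.

For the second we use a standard argument. We may replace $\tilde\Phi(u)$ by $\tilde\Phi(u)+u$. Since $\phi_\B\approx\Phi$, there are numbers $v_n>n$ with $\tilde\Phi(v_n)\le2^{-n}\phi_\B(v_n/n)$. Choose bounded sets $E_n$ and $H_n$ such that $|H_n|\ge\frac12\phi_\B(v_n/n)|E_n|$ and $H_n$ is covered by members of $\B$ of bounded diameter on which $v_n\chi_{E_n}$ has mean greater than $n$. After a dilation, all these sets lie in a disc of diameter $1/n$.

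On the unit torus, take $\lceil1/|H_n|\rceil$ independent random translates of the pair $(E_n,H_n)$, independently for each $n$. By the Borel--Cantelli lemma, almost surely a.e.\ point lies in a translate of $H_n$ for infinitely many $n$. Let $f$ be the supremum of all the translates of the functions $v_n\chi_{E_n}$, extended periodically. Its upper derivative is infinite a.e., and the integral of $\tilde\Phi(f)$ over the torus is $O(\sum_n2^{-n})$.

Finally, apply the weak type estimate to $f\chi_{\{|f|>\lambda/2\}}$ and integrate in $\lambda$. This gives
$$\|M_\B\|_{L^p\to L^p}^p\lesssim\int_1^\infty\Phi(u)u^{-p-1}du\approx(p-1)^{-\alpha-1}\;.$$
For the reverse inequality, take $m\approx1/(p-1)$ in Lemma \ref{l4} and integrate against $u^{-p-1}du$ over $2^{Cm}\le u\le2^{2Cm}$. Since $(p-1)^{p-1}\approx1$, taking $p$th roots completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t3}}\label{s4}

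\begin{proof}[Proof of Theorem \ref{t3}]
Here $D=1$ and $J$ is the set of all positive integers. For the upper bound, we may again assume that $f$ is bounded, compactly supported, and equal to $\sum_kf_k$ as in \eqref{fk}. Put
$$\lambda_k=2^{-k/2}\lambda\;,\qquad\Lambda_k'=2K2^{-k/4}\lambda\;.$$
By \cite{jmz}, the set $O=\bigcup_k\{P_0f_k>\lambda_k/2\}$ satisfies
$$|O|\lesssim\lambda^{-1}\sum_k2^{3k/2}\|f_k\|_1\;.$$
For each $\theta=2^{-j}$, apply Lemma \ref{l2} to $f_k$, $\lambda_k$ and $\Lambda'_k$, obtaining a function $\tilde g_{k,\theta}$. We have $\log(\Lambda'_k/K\lambda_k)=1+k/4$ and $f_k\le2^{2^k+k}\lambda_k$. So Lemma \ref{l1} gives
$$\sum_\theta\|\tilde g_{k,\theta}\|_1\lesssim\frac{4^k}{k+1}\|f_k\|_1\;.$$
Since $\sum_k\Lambda'_k\lesssim\lambda$, we have $L_\theta f\lesssim\lambda+L_\theta(\sum_k\tilde g_{k,\theta})$ a.e.\ outside $O$. The weak type $(1,1)$ of each $L_\theta$ now yields
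$$\Big|\Big\{\sup_jL_{2^{-j}}f>C\lambda\Big\}\Big|\lesssim\frac1\lambda\sum_k\frac{4^k}{k+1}\|f_k\|_1\lesssim\int\frac f\lambda\,\frac{(\Log(f/\lambda))^2}{\log\Log(f/\lambda)}\;.$$

For the lower bound, let $m$ be large, $\ell=\lceil2\log m\rceil$ and $q=\lfloor m/(\ell+1)\rfloor$. Apply Lemma \ref{l3} with
$$A=\{-1,-2,\dots,-(\ell+1)q\}\;,\qquad B=\{q,2q,\dots,mq\}\;,$$
and $\Theta=\{2^{-j}:(\ell+2)q\le j\le mq\}$. Both $A$ and $B$ have at most $m$ elements, $\#\Theta\le2^\ell$, and $r(\theta)=\ell+1$ for every $\theta\in\Theta$. As $\#\Theta\approx m^2/\log m$, inequality \eqref{low2} with $m\approx\Log u$ gives the required lower bound for the halo function.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bateman} M. Bateman, \emph{Kakeya sets and directional maximal operators in the plane}, Duke Math. J. \textbf{147} (2009), 55--77.

\bibitem{blei} R. Blei, \emph{Combinatorial dimension and certain norms in harmonic analysis}, Amer. J. Math. \textbf{106} (1984), 847--887.

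\bibitem{cf} A. C\'ordoba and R. Fefferman, \emph{On differentiation of integrals}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977), 2211--2213.

\bibitem{dm} E. D'Aniello and L. Moonens, \emph{Differentiating along rectangles with fixed shapes in a set of directions}, arXiv:1905.02670.

\bibitem{gt} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{guzman} M. de Guzm\'an, \emph{Differentiation of Integrals in $\R^n$}, Lecture Notes in Math. 481, Springer, 1975.

\bibitem{hagelstein} P. Hagelstein, \emph{Current perspectives on the Halo Conjecture}, Adv. Nonlinear Stud. (2025), doi:10.1515/ans-2023-0157.

\bibitem{hrs} P. Hagelstein, B. Radillo-Murguia, and A. Stokolos, \emph{Probabilistic construction of Kakeya-type sets in $\R^2$ associated to separated sets of directions}, arXiv:2405.17674.

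\bibitem{hszyg} P. Hagelstein and A. Stokolos, \emph{Sharp weak type estimates for a family of Zygmund bases}, Proc. Amer. Math. Soc. \textbf{150} (2022), 2049--2057.

\bibitem{hs} P. Hagelstein and A. Stokolos, \emph{$L^p(\R^2)$ bounds for geometric maximal operators associated to homothecy invariant convex bases}, arXiv:2203.15001.

\bibitem{jmz} B. Jessen, J. Marcinkiewicz, and A. Zygmund, \emph{Note on the differentiability of multiple integrals}, Fund. Math. \textbf{25} (1935), 217--234.

\bibitem{klp} E. Kroc, J. Lee, and M. Pramanik, \emph{Directional maximal operators in the plane}, arXiv:2608.23871.

\bibitem{mart} H. Martikainen, \emph{The Zygmund conjecture and the geometry of multiparameter maximal operators}, arXiv:2609.23895.

\bibitem{moonens} L. Moonens, \emph{Differentiating along rectangles in lacunary directions}, arXiv:1605.04734.

\bibitem{nsw} A. Nagel, E. M. Stein, and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978), 1060--1062.

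\bibitem{rudin} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. \textbf{9} (1960), 203--227.

\bibitem{sjsj} P. Sj\"ogren and P. Sj\"olin, \emph{Littlewood--Paley decompositions and Fourier multipliers with singularities on certain sets}, Ann. Inst. Fourier (Grenoble) \textbf{31} (1981), 157--175.

\bibitem{stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{stok} A. M. Stokolos, \emph{On the differentiation of integrals of functions from $L\phi(L)$}, Studia Math. \textbf{88} (1988), 103--120.

\end{thebibliography}

\end{document}
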